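# The sharp range and stability of extremal critical collapse

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kehle and Unger proved that extremal Reissner–Nordström black holes lie on the black hole formation threshold of the Einstein–Maxwell–Vlasov system, provided the particle mass $\mathfrak m$ is sufficiently small. We prove this in the optimal range $0\le\mathfrak m<|\mathfrak e|$, where $\mathfrak e$ is the particle charge. More precisely, particles with angular momentum at least $\ell_{\min}$ can form an exactly extremal critical black hole of mass $M$ if and only if $\mathfrak m^2+\ell_{\min}^2/M^2<\mathfrak e^2$. We also prove stability. There is an open cube in phase space such that every smooth distribution supported in it, with particle number below a fixed supercritical bound, disperses if its charge exceeds its mass and collapses otherwise. In this class the threshold is a smooth hypersurface of extremal black holes.

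## 1 Introduction

A solution of the Einstein equations with regular data on $\mathbb R^3$ may disperse, or it may collapse to a black hole. The solutions separating these outcomes are called *critical*, and since Choptuik [Cho93] they have mostly been studied numerically. Kehle and Unger [KU24] gave the first rigorous examples. For the Einstein–Maxwell–Vlasov system, they constructed families which pass from dispersion to collapse through an extremal Reissner–Nordström black hole, and they named this *extremal critical collapse*.

Their solutions approximate charged null dust. This requires a specially chosen distribution function and a particle mass $\mathfrak m$ below an unspecified small constant. In the other direction, Reall [Rea24] showed that an exactly extremal horizon cannot form if $\mathfrak m\ge|\mathfrak e|$. We close this gap and also determine the role of angular momentum.

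**Theorem 1.** *Let $M>0$, $\mathfrak e\neq0$, $\mathfrak m\ge0$, and $\ell_{\min}\ge0$ satisfy*
$$\mathfrak m^2+\frac{\ell_{\min}^2}{M^2}<\mathfrak e^2.\tag{1.1}$$
*Then there is a smooth family $\{\Psi_\lambda\}_{\lambda\in[0,1]}$ of smooth, spherically symmetric, asymptotically flat Einstein–Maxwell–Vlasov data on $\mathbb R^3$, with Hawking mass $m<r/2$ and particle angular momenta $\ell\ge\ell_{\min}$, whose maximal developments $\mathcal D_\lambda$ behave as follows for some $\lambda_*\in(0,1)$.*

1. *$\mathcal D_0$ is Minkowski space. For $0<\lambda<\lambda_*$, $\mathcal D_\lambda$ is future causally geodesically complete and disperses. It is superextremal Reissner–Nordström near spatial infinity.*
2. *$\mathcal D_{\lambda_*}$ contains a black hole but no trapped surface. At late advanced times, its exterior and event horizon are exactly extremal Reissner–Nordström with mass $M$.*
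3. *For $\lambda>\lambda_*$, $\mathcal D_\lambda$ contains a black hole and an open set of trapped spheres. At late advanced times, its exterior and event horizon are exactly subextremal Reissner–Nordström.*

*Each $\mathcal D_\lambda$ is past causally geodesically complete, has complete null infinities, and is flat near the center for all time.*

*Conversely, if (1.1) fails, then no spherically symmetric data on $\mathbb R^3$ with $m<r/2$ and $\ell\ge\ell_{\min}$ have a development as in Part 2.*

Taking $\ell_{\min}=0$ extends [KU24, Theorem 1] to all $0\le\mathfrak m<|\mathfrak e|$. Dispersion is quantified in Proposition 4.3.

### 1.1 Stability of the threshold

The families in Theorem 1 are obtained by scaling the amplitude of a fixed profile. Only the support of the profile is restricted.

**Theorem 2.** *Assume (1.1). There exist $N_1>0$ and an open cube $B\subset\{\ell>\ell_{\min}\}$ in the space of area-radius, radial momentum, and angular momentum with the following properties. Let*
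$$\mathfrak S\doteq\Big\{\varphi\in C_c^\infty(B):\varphi\ge0,\ 0<\textstyle\int\varphi\le N_1\Big\}.$$
*Each $\varphi\in\mathfrak S$ is the particle density of a Cauchy data set with $m<r/2$. Let $\tilde M$ and $\tilde e$ be its ADM mass and total charge.*

1. *The development is as in Part 1, 2, or 3 of Theorem 1 (with mass $\tilde M$) according as $|\tilde e|>\tilde M$, $|\tilde e|=\tilde M$, or $|\tilde e|<\tilde M$. The assertions about the past, null infinity, and the center also hold.*
2. *The level sets of $|\tilde e|/\tilde M$ are smooth hypersurfaces, transverse to the rays $\lambda\mapsto\lambda\varphi$. Every ray crosses $\mathfrak B_{\rm crit}\doteq\{|\tilde e|=\tilde M\}$ exactly once.*

Thus every continuous path in $\mathfrak S$ from dispersion to collapse exhibits extremal critical collapse. This proves the codimension-one picture of [KU24, Conjecture 3] for our families and for perturbations supported in $B$. The perturbations need not be small in any norm.

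**Remark 1.1.** We do not treat perturbations with arbitrary support, which could leave matter near the horizon forever. That form of the conjecture remains open. We also do not pursue the sharp decay rate for massive particles.

### 1.2 Relation to previous work

Kehle and Melo de Oliveira [KM26] formed extremal black holes from charged *dust* for all $0<\mathfrak m<|\mathfrak e|$, and stated the expectation that this extends to Vlasov matter. Theorem 1 confirms it. For charged scalar fields, Lee [Lee26] proved that gluing to an extremal horizon is possible exactly when $(\mathfrak e^2-\mathfrak m^2)M^2>\frac14$, as conjectured by Hod and Piran [HP26]. Condition (1.1) is a kinetic counterpart. Both constructions use characteristic gluing, and neither shows that the black hole is critical, which requires global control of nearby large solutions. Our proof of the converse in Theorem 1 adapts arguments from these two papers.

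Angelopoulos, Kehle, and Unger [AKU26] showed that the extremal threshold is a $C^1$ hypersurface for a neutral scalar field near Reissner–Nordström. That model has no regular center, so dispersion does not arise there.

East [Eas25] studied Vlasov shells with $\mathfrak e/\mathfrak m=1.25$ numerically. In his families the critical solution is extremal for $\ell/(\mathfrak mM)$ below about $0.67$, while (1.1) gives the optimal bound $0.75$ over all families. The inequality (1.1) appears in his paper as a condition on test particle orbits. He also observed a dispersal time with critical exponent $-\frac12$, which we prove for our data in Corollary 4.4.

Prószyński [Pro83] found extremal critical collapse for thin shells in the sense of Israel [Isr66]. Splitting of uncharged thin shells of orbiting particles was studied by Gleiser and Ramirez [GR08]. Static thin shells were obtained as Vlasov limits in [And07, Tha18], and global existence for outgoing uncharged Vlasov matter was proved in [AKR08].

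### 1.3 Outline of the paper

**Section 2** records the equations, the local theory, and the gauge.

**Section 3** solves a singular model explicitly: a thin shell which bounces and then splits into a fan.

**Section 4** shows that Vlasov solutions follow this model for all time. This proves Theorem 2 and the existence part of Theorem 1.

**Section 5** proves that (1.1) is necessary.

## 2 The Einstein–Maxwell–Vlasov system in spherical symmetry

### 2.1 The equations

We use the conventions of [KU24, Section 3]:
$$\mathrm{Ric}-\tfrac12\mathrm{Scal}\,g=2(T^{\rm EM}+T),\qquad\nabla^\alpha F_{\mu\alpha}=\mathfrak e\,\mathcal N_\mu,\qquad Xf=0.$$
Here $\mathcal N$ and $T$ are the first and second moments of $f\ge0$, and $X$ generates the Lorentz force flow. Replacing $F$ by $-F$ if necessary, we take $\mathfrak e>0$. All solutions are smooth and spherically symmetric, and have admissible momentum in the sense of [KU24, Section 3.2]. The last condition holds if $f$ has locally compact momentum support with $\ell$ bounded below. A *particle* is a trajectory in the support of $f$.

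From now on, $g$ and $\nabla$ refer to the two-dimensional quotient, whose boundary $\Gamma$ is the center. Let $r$ be the area-radius, $Q=\mathfrak en$ the enclosed charge, and $\varpi$ the renormalized Hawking mass. Set
$$D\doteq g(\nabla r,\nabla r)=1-\frac{2m}r=1-\frac{2\varpi}r+\frac{Q^2}{r^2},\qquad\kappa\doteq\frac\varpi{r^2}-\frac{Q^2}{r^3}.$$
Let $*$ act as $+1$ on outgoing and $-1$ on ingoing null vectors. It is parallel and skew. The projected momentum $p=d/ds$ of a particle with conserved angular momentum $\ell$ satisfies
$$-g(p,p)=\mu^2\doteq\mathfrak m^2+\ell^2/r^2.$$
We define
$$w\doteq p(r),\qquad E\doteq(*p)(r),\qquad y\doteq E+w,\qquad\text{so that}\quad E^2-w^2=\mu^2D.$$
If $g=-\Omega^2du\,dv$ and $\chi$ is the rapidity of $p$, put
$$d\nu\doteq\pi r^2\Omega^2f\,dp^udp^v=2\pi f\,\ell\,d\ell\,d\chi.$$
Identifying vectors with covectors, the reduced equations of [KU24, Section 3.2] read
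$$\nabla_pp=\frac{\ell^2}{r^3}\nabla r+\frac{\mathfrak e^2n}{r^2}\,{*p},\tag{2.1}$$
$$\nabla^2r=\kappa g-\frac1r\int{*p}\otimes{*p}\,d\nu,\tag{2.2}$$
$$dn=\int{*p}\,d\nu,\qquad d\varpi=\int\Big(E+\frac{\mathfrak e^2n}r\Big){*p}\,d\nu,\tag{2.3}$$
$$-\mathrm{Scal}(g)=\frac{6Q^2}{r^4}-\frac{4\varpi}{r^3}+\frac2{r^2}\int\Big(\mu^2+\frac{\ell^2}{r^2}\Big)d\nu.\tag{2.4}$$

On an outward achronal curve with parameter $t$, particles are counted by the measure $d\mathbf n\doteq g(*p,\partial_t)\,d\nu\,dt$. The flow preserves this measure. Indeed, multiplying $f$ by a function constant along trajectories gives another solution of the Vlasov equation, and its current is conserved.

### 2.2 The local theory

We use Birkhoff's theorem and the following two results.

**Fact 1** ([KU24, Sections 3.3–3.5]). Smooth characteristic or spacelike data which satisfy the constraints and are flat near the center have a unique smooth local development.

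The spacelike statement in [KU24] is written for time-symmetric data, but that symmetry plays no role in the iteration. For $\mathfrak m>0$, see also [BC73].

**Fact 2** (extension principle, [KU24, Section 3.4]). Suppose a solution is defined on a closed characteristic rectangle minus its future vertex. If the volume is finite and $\log r$ is bounded, then the solution extends smoothly past the vertex.

### 2.3 Seed data

A *seed* is a smooth compactly supported function $\varphi(r,w,\ell)\ge0$ on $(0,\infty)\times\mathbb R\times(0,\infty)$. Starting from $n=\varpi=0$ at $r=0$, solve
$$\frac{dn}{dr}=\iint\varphi\,dw\,d\ell,\qquad\frac{d\varpi}{dr}=\iint\Big(\sqrt{w^2+\mu^2D}+\frac{\mathfrak e^2n}r\Big)\varphi\,dw\,d\ell.\tag{2.5}$$
If $D$ stays positive, we define data on $\Sigma=\mathbb R^3$ by
$$\bar g=\frac{dr^2}D+r^2g_{S^2},\qquad\bar k=-\frac{\iint w\varphi\,dw\,d\ell}{rD^{3/2}}\,dr^2,\qquad Q=\mathfrak en,\qquad f=\frac{D\varphi}{2\pi\ell}.$$
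On $\Sigma$ the vector $\nabla r$ is tangent and $d\chi=dw/E$, so $d\mathbf n=\varphi\,dr\,dw\,d\ell$. The Gauss and Hamiltonian constraints are (2.3) along $\Sigma$, which is (2.5). The momentum constraint is the mixed component of (2.2), which is the formula for $\bar k$. Outside the matter, $\Sigma$ is a static slice of Reissner–Nordström.

### 2.4 The affine null gauge

To the future of $\Sigma$ we use affine null coordinates (see [Win13]). Let $L$ be the outgoing geodesic null vector field which is parallel along $\Gamma\cup\Sigma$ and has $Lr=1$ on $\Gamma$. Then $L=-\nabla u$ for a function $u$, whose level sets we call $C_u$. Let $\underline L$ be ingoing null with $g(L,\underline L)=-1$. Define $x$ by $Lx=1$, with $x=0$ on $\Gamma$ and $\underline Lx=-\frac12$ on $\Sigma$. Then
$$g=-V\,du^2-2\,du\,dx,\qquad L=\partial_x,\qquad\underline L=\partial_u-\tfrac12V\partial_x,\qquad\nabla_{\underline L}L=\tfrac12V_xL.$$
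By construction, $V=1$ and $V_x=0$ on $\Gamma\cup\Sigma$. Put
$$a\doteq Lr,\qquad b\doteq-2\underline Lr,\qquad P\doteq p(u).$$
In the flat interior, $r=x$ and $a=b=V=1$. In general $D=ab$ and $p=P\underline L+\frac{\mu^2}{2P}L$, so
$$y=\mu^2a/P,\qquad E-w=Pb.\tag{2.6}$$

Along $C_u$ we have $d\mathbf n=P\,d\nu\,dx$. With integration over momenta understood, (2.2)–(2.4) give
$$da=-\frac Pr\,d\mathbf n,\qquad d(rb)=\Big(1-\frac{Q^2}{r^2}\Big)dx-\frac{\mu^2}P\,d\mathbf n,\qquad d\varpi=\Big(E+\frac{\mathfrak e^2n}r\Big)d\mathbf n,\tag{2.7}$$
$$dV_x=\Big(\frac{6Q^2}{r^4}-\frac{4\varpi}{r^3}\Big)dx+\frac{2(\mu^2+\ell^2/r^2)}{r^2P}\,d\mathbf n.\tag{2.8}$$
The equation of motion (2.1) becomes
$$\frac{dx}{du}=\frac12\Big(\frac{\mu^2}{P^2}-V\Big),\qquad\frac{dP}{du}=\frac12V_xP-\frac{\ell^2a}{r^3P}-\frac{\mathfrak e^2n}{r^2}.\tag{2.9}$$
The matter enters (2.9) only through integrals against $\mathbf n$. This is why the size of $f$ will not matter.

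We will also use Raychaudhuri's monotonicity, which follows from (2.2): $a$ is nonincreasing along $C_u$, and $b>0$ is preserved along future ingoing null rays.

## 3 A singular model: a thin shell which bounces and splits

### 3.1 The parameters

By (1.1), we can fix $\ell_0>\ell_{\min}$ and a radius $R$ such that
$$r_{\rm c}\doteq\frac{\ell_0}{\sqrt{\mathfrak e^2-\mathfrak m^2}}<M<R<r_{\rm s}\doteq\sqrt3\,r_{\rm c}.$$
Let $\mu_0(r)$ be the value of $\mu$ at $\ell=\ell_0$, and set
$$\psi(r)\doteq\frac{\mathfrak e^2-\mu_0^2}r,\qquad\text{so that}\quad\psi'(r)=\frac{\mathfrak m^2+3\ell_0^2/r^2-\mathfrak e^2}{r^2}.\tag{3.1}$$
Then $\psi>0$ for $r>r_{\rm c}$, $\psi'>0$ for $r<r_{\rm s}$, and $\psi$ has its global maximum at $r_{\rm s}$.

Let $N_*\doteq M/\mathfrak e$ and $U_N\doteq\mu_0+\frac N2\psi$. We have
$$\mathfrak e-U_{N_*}=(\mathfrak e-\mu_0)\Big(1-\frac{N_*(\mathfrak e+\mu_0)}{2r}\Big).\tag{3.2}$$
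This is positive at $r=R$. Hence $E_0\doteq\mathfrak e-\frac12N_*\psi(R)$ exceeds $\mu_0(R)$, and we may define
$$w_0\doteq\sqrt{E_0^2-\mu_0(R)^2},\qquad H_N\doteq E_0+\tfrac12N\psi(R)=\mathfrak e+\tfrac12(N-N_*)\psi(R).$$

### 3.2 The thin shell

For $N\ge0$, consider
$$\frac{d\rho}{du}=\frac12\Big(\frac{\mu_0(\rho)^2}{\Pi^2}-1\Big),\qquad\frac{d\Pi}{du}=-\frac{\ell_0^2}{\rho^3\Pi}+\frac N2\psi'(\rho),\tag{3.3}$$
with $\rho(0)=R$. We call $\Pi(0)=E_0+w_0$ the *ingoing case* and $\Pi(0)=E_0-w_0$ the *outgoing case*. Put
$$\bar E\doteq\tfrac12(\mu_0^2/\Pi+\Pi),\qquad\bar w\doteq\tfrac12(\mu_0^2/\Pi-\Pi)=\Pi\,\frac{d\rho}{du}.$$
The quantity $\bar E+\frac N2\psi(\rho)$ is conserved and equals $H_N$. Since $\bar E^2-\bar w^2=\mu_0^2$, it follows that
$$\bar w^2=(H_N-U_N)(H_N-U_N+2\mu_0),\tag{3.4}$$
$$\Big(\bar E-\frac{\mu_0^2N}\rho\Big)^2-\bar w^2=\mu_0^2\Big(1-\frac{2NH_N}\rho+\frac{\mathfrak e^2N^2}{\rho^2}\Big).\tag{3.5}$$
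Equation (3.5) is Israel's junction condition for a shell of $N$ orbiting particles, with flat interior and exterior parameters $(NH_N,\mathfrak eN)$. The exterior is superextremal for $0<N<N_*$ and extremal with mass $M$ for $N=N_*$.

**Lemma 3.1.** *There is $N_1>N_*$ such that the following holds for $N\in[0,N_1]$.*

1. *In the ingoing case, $\rho$ decreases to a radius $r_{\rm b}(N)>r_{\rm c}$ at a time $u_{\rm b}$ and then increases. In the outgoing case, it increases. In both cases it reaches $r_{\rm s}$ at a finite time $u_{\rm s}$, with $\bar w>0$. These quantities are continuous in $N$.*
2. *If $N\ge N_*$, the horizon radii of the exterior satisfy $r_{\rm b}(N)<r_-\le r_+<R$.*
3. *The quantity $\bar E-\mu_0^2N/\rho$ is positive. It exceeds $|\bar w|$ when $\rho\ge R$.*

*Proof.* The last factor in (3.2) is increasing in $r$, negative at $r_{\rm c}$, and positive at $M$. Let $r_*\in(r_{\rm c},M)$ be its zero. Since $N_*\mu_0(r_*)<r_*$, we can choose $r_0\in(r_{\rm c},r_*)$ with $N_*\mu_0(r_0)<r_0$. If $N_1$ is close to $N_*$, then for all $N\le N_1$,
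$$U_N'=\mu_0'\Big(1-\frac{N\mu_0}r\Big)-\frac{N\psi}{2r}<0\quad\text{on }[r_0,\infty),$$
$$U_N(r_0)-H_N=\big(U_{N_*}(r_0)-\mathfrak e\big)+\tfrac12(N_*-N)\big(\psi(R)-\psi(r_0)\big)>0.$$
Also $U_N(R)-H_N=\mu_0(R)-E_0<0$. So $H_N-U_N$ has exactly one zero $r_{\rm b}(N)$ in $[r_0,\infty)$, and this zero is simple and less than $R$. Part 1 follows from (3.4).

Part 2 holds at $N_*$, where $r_{\rm b}=r_*$ and $r_\pm=M$. It persists after decreasing $N_1$.

For Part 3, note that $\bar E-\mu_0^2N/\rho=H_N-N(\mathfrak e^2+\mu_0^2)/(2\rho)$ increases with $\rho$. At $r_{\rm b}$ it equals $\mu_0(1-N\mu_0/r_{\rm b})>0$. Finally, the right side of (3.5) is positive for $\rho\ge R$. ∎

From now on, constants in $\lesssim$, $\sim$, and $O(\cdot)$ depend only on the parameters fixed so far, unless stated otherwise. In particular, they are uniform in $N\in[0,N_1]$.

### 3.3 The fan

At $r_{\rm s}$ we let the shell separate into layers labeled by $n\in[0,N]$. Each layer moves with constant enclosed mass and charge, as for charged dust [Ori90]. With $E_{\rm s}\doteq\bar E(u_{\rm s})$ and $\psi_{\rm s}\doteq\psi(r_{\rm s})$, define the following functions of $(n,r)$:
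$$\varpi_\circ\doteq E_{\rm s}n+\tfrac12\psi_{\rm s}n^2,\qquad E_\circ\doteq\frac{d\varpi_\circ}{dn}-\frac{\mathfrak e^2n}r,\qquad D_\circ\doteq1-\frac{2\varpi_\circ}r+\frac{\mathfrak e^2n^2}{r^2},$$
$$w_\circ\doteq\sqrt{E_\circ^2-\mu_0^2D_\circ},\qquad y_\circ\doteq E_\circ+w_\circ.$$
We also set
$$\Phi\doteq\frac{\mathfrak e^2n}{r^2}+\frac1y\Big(\frac{\ell^2D}{r^3}-\mu^2\kappa\Big),\tag{3.6}$$
and write $\Phi_\circ$ for its value at $(y,\varpi,\ell)=(y_\circ,\varpi_\circ,\ell_0)$.

**Lemma 3.2.** *There is $r_1\in(R,r_{\rm s})$ such that $E_\circ,D_\circ,w_\circ\sim1$ on $[0,N]\times[r_1,\infty)$. On this set,*
$$\partial_r\log y_\circ=\frac{\Phi_\circ}{w_\circ},\qquad\partial_n\log y_\circ=\frac{\psi_{\rm s}-\psi}{w_\circ}-\frac{\mu_0^2}{ry_\circ}.\tag{3.7}$$
*Moreover,*
$$y_\circ(n,r_{\rm s})=\mu_0(r_{\rm s})^2\Big(\frac1{\Pi(u_{\rm s})}-\frac n{r_{\rm s}}\Big).\tag{3.8}$$

*Proof.* Direct differentiation gives
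$$\partial_nE_\circ=\psi_{\rm s}-\psi-\frac{\mu_0^2}r,\qquad\partial_nD_\circ=-\frac{2E_\circ}r,\qquad\partial_nw_\circ^2=2E_\circ(\psi_{\rm s}-\psi).$$
Let $r\ge r_{\rm s}$. By Lemma 3.1, $E_\circ\ge E_{\rm s}-\mu_0(r_{\rm s})^2N/r_{\rm s}>0$. Since $\varpi_\circ(N)=NH_N$, it follows that $D_\circ\ge D_\circ(N,r)>0$. Since $\psi\le\psi_{\rm s}$, it also follows that $w_\circ^2\ge w_\circ^2(0,r)\ge\bar w(u_{\rm s})^2$.

All three functions are continuous in $1/r$ up to $1/r=0$. Compactness gives the uniform bounds and the radius $r_1$.

The formulas (3.7) follow from the derivatives above, together with $\partial_rE_\circ=\mathfrak e^2n/r^2$ and $\partial_rD_\circ=2\kappa|_{\varpi=\varpi_\circ}$. At $r=r_{\rm s}$ we have $w_\circ=\bar w(u_{\rm s})$ for all $n$, which gives (3.8). ∎

## 4 Bouncing Vlasov beams and the proofs of the main theorems

### 4.1 A guide to the proof

Let $B$ be the open cube of half-side $\delta$ centered at $(r,w,\ell)=(R,-w_0,\ell_0)$. Fix $\varphi\in\mathfrak S$ and let $N\doteq\int\varphi$. Time reversal replaces $w$ by $-w$. It therefore suffices to study future developments, provided we also treat seeds in the reflected cube. These are the ingoing and outgoing cases of Section 3.2.

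*The near region.* Relative to the thin shell, the particles obey a perturbed one-dimensional Vlasov–Poisson system with coupling proportional to $\psi'(\rho)$. For $\rho<r_{\rm s}$ the interaction is attractive. A modulated energy, in the spirit of [Bre00], keeps the beam thin through the bounce, however often the particles cross.

*The far region.* For $r>r_{\rm s}$ the interaction is repulsive, and we compare with the fan. The terms containing the pointwise density have a favorable sign for the fastest and slowest particles at each point. This gives a maximum principle which holds up to infinity.

The small parameters are chosen in the following order: $\varepsilon$ in Proposition 4.3, then $\tau$ and $\sigma$ in Proposition 4.2, and finally $\delta$.

### 4.2 Estimates on the initial data

**Lemma 4.1.** *For small $\delta$, we have $D\sim1$ on $\Sigma$, and every particle on $\Sigma$ satisfies*
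$$E=E_0-\mu_0(R)^2n/R+O(\delta).\tag{4.1}$$
*If $\varphi=N\hat\varphi$ with $\hat\varphi$ fixed, then*
$$\tilde M/N=H_N+O(\delta),\qquad\partial_N(\tilde M/N)=\tfrac12\psi(R)+O(\delta).\tag{4.2}$$

*Proof.* Put $\hat n=n/N$ and $\hat\varpi=\varpi/N$. Then $\hat n$ is independent of $N$, and (2.5) has the form
$$\frac{d\hat\varpi}{dr}=\iint G(N,\hat n,\hat\varpi;r,w,\ell)\,\hat\varphi\,dw\,d\ell.$$
If the last three arguments of $G$ are frozen at the center of the cube, the solution is $\hat\varpi=E_0\hat n+\frac N2\psi(R)\hat n^2$. Along this solution, the square root in (2.5) equals $E_0-\mu_0(R)^2n/R$. By Lemma 3.1 this exceeds $w_0$, so $D\gtrsim1$ and $G$ is smooth nearby.

Unfreezing changes $G$ and its first derivatives by $O(\delta)$. Apply Grönwall's inequality, with the probability measure $d\hat n$, to the equation and to its $N$-derivative. This proves (4.1), (4.2), and the bound on $D$ for $r\le R+\delta$. For larger $r$, use (4.2) and Lemma 3.1. ∎

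### 4.3 The near region

Normalize $u$ to vanish at $\Sigma\cap\{r=R-\delta\}$, and let $u_0<0$ be its value at $\Sigma\cap\{r=R+\delta\}$. For small $\tau,\sigma>0$, let $u_1\doteq u_{\rm s}-\tau$ and
$$\mathcal T\doteq\{u_0\le u\le u_1,\ x\le\rho(u)+\sigma\}\cap J^+(\Sigma).$$
Let $\mathcal Z$ be its outer boundary $\{x=\rho+\sigma\}$.

**Proposition 4.2.** *If $\sigma$ is small, and $\delta$ is small depending on $\sigma$ and $\tau$, then the data extend to a smooth solution on $\mathcal T$. Every particle satisfies*
$$|x-\rho|+|P-\Pi|\le C_\tau\delta^{1/4}.\tag{4.3}$$
*For $u\ge0$ and $|x-\rho|\le\sigma$,*
$$(r,V,a,b)=\Big(\rho,\ 1,\ 1-\frac{\Pi n}\rho,\ 1-\frac{\mu_0(\rho)^2n}{\rho\Pi}\Big)+O\big(|x-\rho|+C_\tau\delta^{1/4}\big).\tag{4.4}$$

*Proof.* For each particle, put
$$\xi\doteq x-\rho,\qquad\zeta\doteq P-\Pi,\qquad\eta\doteq|\xi|+|\zeta|+\delta.$$

**Step 1: the data.** The tangent to $\Sigma$ is $\partial_r=\frac1{2a}L-\frac1b\underline L$. Since $L$ is parallel along $\Sigma$, (2.2) and (2.6) give
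$$d\log a=\frac\kappa D\,dr-\frac{\mu^2}{ry}\,d\mathbf n.$$
By (4.1), $y=y_0-\mu_0(R)^2n/R+O(\delta)$, where $y_0\doteq\mu_0(R)^2/\Pi(0)$. This is bounded below by Lemma 3.1. Integrating gives $a=y/y_0+O(\delta)$, and hence $P=\Pi(0)+O(\delta)$.

It follows that $a,b\sim1$, $u=O(\delta)$, and $x=R+O(\delta)$ on $\Sigma\cap\{|r-R|\le\delta\}$. Thus $\eta\lesssim\delta$ on $\Sigma$.

**Step 2: rough bounds.** Suppose the solution exists for $u<u_f$, and make the bootstrap assumption $\eta\le\sigma/2$. Then $P\sim1$, the region $x\le\rho-\sigma/2$ is flat, and each cone has $\mathbf n$-measure at most $N_1$.

Integrate (2.7) and (2.8) outward, from the flat region or from $\Sigma$. As long as $r\sim1$, this bounds $a$, $b$, $\varpi$, and $V_x$ in turn. Since $\partial_xr=a$, the condition $r\sim1$ persists for small $\sigma$. Therefore, for $|x-\rho|\le\sigma$,
$$|a|+|b|+|\varpi|+|V_x|\lesssim1,\qquad|r-\rho|+|V-1|\lesssim\sigma.\tag{4.5}$$
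The right sides of (2.9) are now bounded. Since $|u_0|\lesssim\delta$, we obtain $\eta\lesssim\delta$ for $u\le0$.

**Step 3: the force.** For $u\ge0$, each cone starts in the flat region and meets every particle. Let $\langle\cdot\rangle$ be the average with respect to $\mathbf n/N$. It commutes with $d/du$. A prime on a particle variable refers to a second particle, over which we average. Define
$$\Delta\doteq\langle|x-x'|\rangle\le\eta+\langle\eta\rangle,\qquad\varsigma\doteq\langle\operatorname{sgn}(x-x')\rangle=\frac{2n}N-1.$$
Equations (2.7) and (2.8) give $|a-1|+|\varpi|+|V_x|\lesssim n$. The integral of $n$ along the cone up to $x$ is at most $N\Delta$. Hence $|r-x|+|V-1|\lesssim\Delta$. Inserting this back into (2.7) and (2.8), we find at each particle
$$a=1-\frac{\Pi n}\rho+O(\langle\eta\rangle),\qquad\frac12V_x=\frac{\mathfrak m^2+2\ell_0^2/\rho^2}{\rho^2\Pi}\,n+O(\eta+\langle\eta\rangle).$$
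By (3.1), the terms proportional to $n$ in the equation for $P$ in (2.9) add up to $\psi'(\rho)n$. Subtracting (3.3) yields
$$\frac{d\xi}{du}=O(\eta+\langle\eta\rangle),\qquad\frac{d\zeta}{du}=\frac N2\psi'(\rho)\,\varsigma+O(\eta+\langle\eta\rangle).\tag{4.6}$$
By (4.5), $r$ and $V$ are uniformly Lipschitz in $x$. With $\beta\doteq\mu_0(\rho)^2/\Pi^3$, the first equation in (2.9) therefore gives
$$\frac d{du}(x-x')=-\beta(\zeta-\zeta')+O\big(|x-x'|+\delta+\eta^2+\eta'^2+\langle\eta^2\rangle\big).\tag{4.7}$$

**Step 4: the energy.** In this step, constants may depend on $\tau$. Let $\omega\doteq N\psi'(\rho)/\beta$. Since $\rho<r_{\rm s}$ on $[0,u_1]$, we have $\omega>0$ and $|d\omega/du|\lesssim\omega$. From (4.6) and (4.7),
$$\frac d{du}(\xi^2+\zeta^2)=N\psi'\varsigma\zeta+O\big(\eta^2+\langle\eta^2\rangle\big),$$
$$\frac d{du}(\omega\Delta)=-N\psi'\varsigma\zeta+N\psi'\big\langle\operatorname{sgn}(x-x')\,\zeta'\big\rangle+O\big(\omega\Delta+\delta+\eta^2+\langle\eta^2\rangle\big).$$
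By antisymmetry, averaging $\langle\operatorname{sgn}(x-x')\zeta'\rangle$ over the unprimed particle gives $-\langle\varsigma\zeta\rangle$. The main terms therefore cancel in the derivative of
$$I\doteq\big\langle\xi^2+\zeta^2+\tfrac12\omega\Delta\big\rangle.$$
Thus $dI/du\lesssim I+\delta$. Since $I(0)\lesssim\delta$, we get $I\lesssim\delta$.

For a single particle, let $J\doteq\xi^2+\zeta^2+\omega\Delta$. Adding the two identities gives
$$\frac{dJ}{du}\lesssim J+\langle|\zeta|\rangle+\delta\lesssim J+\delta^{1/2}.$$
Hence $J\lesssim\delta^{1/2}$. This proves (4.3) and improves the bootstrap assumption. Integrating (2.7) once more gives (4.4).

**Step 5: continuation.** The solution is electrovacuum near $\mathcal Z$. By Birkhoff's theorem we may prolong the cones to $x=\rho+2\sigma$, and (4.5) persists. In the strip $|x-\rho|\le2\sigma$ we have $r\sim1$, the volume $\iint du\,dx$ is finite, and ingoing null rays have bounded speed $dx/du=-V/2$.

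Fact 2 therefore excludes a first singular point on $\{u=u_f\}$, and Fact 1 continues the solution to a later cone. Fact 1 also starts the argument at the electrovacuum cone $C_{u_0}$. By continuity, the solution exists on all of $\mathcal T$. ∎

### 4.4 The far region

For a particle with $y>0$ and $r\ge r_1$, define its rapidity relative to the fan by
$$\theta\doteq\log\frac y\mu-\log\frac{y_\circ(n,r)}{\mu_0(r)}.$$

**Proposition 4.3.** *There is $\varepsilon>0$ with the following property. Consider smooth data on a complete outgoing cone $C_{u_1}$ with a flat vertex, compactly supported $f$, and particle number $N$. Suppose that every particle satisfies*
$$r>r_1,\qquad y>0,\qquad|\log(\ell/\ell_0)|<\varepsilon,\qquad|\theta|<\varepsilon.$$
*Then the future development covers $\{u\ge u_1,\ x\ge0\}$, and the following holds.*

1. *All particles satisfy $r\ge r_1$ and $r\gtrsim1+u$.*
2. *The metric is $g=-\frac ba\,du^2-\frac2a\,du\,dr$, where $a,b\sim1$ and $|a-1|+|b-1|\lesssim(1+u)^{-1}$.*
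3. *In a frame consisting of $L$, $\underline L$, and unit vectors on the spheres, the components of $F$, $\mathcal N$, and $T$ are bounded by $C(1+u+r)^{-2}$. Here $C$ may depend on $\sup f$.*
4. *The spacetime is future causally geodesically complete, $\mathcal I^+$ is future complete, and every ingoing radial null ray reaches the center.*

*Proof.* **Step 1: the equation for $\theta$.** For two particles at the same point, (2.6) gives
$$c\doteq g(p,*p')=\frac{\mu^2P'}{2P}-\frac{\mu'^2P}{2P'}=\mu\mu'\sinh(\theta-\theta').\tag{4.8}$$
By (2.3), $dn/ds=\int c\,d\nu'$ along a particle. Next differentiate $y=(p+*p)(r)$ using (2.1) and (2.2). Since $g(*p',p+*p)=y\mu'^2/y'$, we obtain
$$\frac d{ds}\log y=\Phi-\int c\,\frac{\mu'^2}{ry'}\,d\nu',$$
with $\Phi$ as in (3.6). Combining this with (3.7) gives
$$\frac{d\theta}{ds}=\mathcal R-\int c\left[\frac{\psi_{\rm s}-\psi}{w_\circ}-\frac{\mu_0^2}{ry_\circ}\Big(1-\frac{\mu'}{\mu_0}e^{-\theta'}\Big)\right]d\nu',\tag{4.9}$$
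where
$$\mathcal R\doteq\Phi-\frac w{w_\circ}\Phi_\circ-w\,\partial_r\log\frac\mu{\mu_0}.$$

To estimate $\mathcal R$, note that
$$\Big|\log\frac\mu{\mu_0}\Big|\le\varepsilon,\qquad\Big|\partial_r\log\frac\mu{\mu_0}\Big|=\frac{\mathfrak m^2|\ell^2-\ell_0^2|}{r^3\mu^2\mu_0^2}\lesssim\frac\varepsilon{r^3}.$$
The second expression vanishes if $\mathfrak m=0$. The quantities $E=\frac12(y+\mu^2D/y)$, $w=\frac12(y-\mu^2D/y)$, and $\Phi$ are affine in $\varpi$. So Lemma 3.2 implies, whenever $r\ge r_1$ and $|\theta|\le1$,
$$|E-E_\circ|+|w-w_\circ|+r^2|\mathcal R|\lesssim|\theta|+\varepsilon+|\varpi-\varpi_\circ|.\tag{4.10}$$

**Step 2: the maximum principle.** Fix a constant $A\ge2\sup\mu_0^2/(ry_\circ)$, uniform in $N$, and let $\Lambda\doteq2e^{AN_1}$. For a large constant $K$, put
$$h(r)\doteq\varepsilon\exp\big(K/r_1-K/r\big).$$
We will choose $\varepsilon$ after $K$, so that $h$ is uniformly small. We claim that all particles satisfy $r>r_1$ and
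$$(e^{An}-\Lambda)\,h(r)<\theta<e^{An}h(r).\tag{4.11}$$
This holds on $C_{u_1}$. The support of $f$ over the causal past of any point is compact. It therefore suffices to exclude a first point of equality, in whose causal past the non-strict inequalities hold.

In that past, $a>0$ on the matter by (2.6), and $a$ is constant along cones elsewhere. Thus $r$ and $h(r)$ increase along each cone. By (2.7), $d(\varpi-\varpi_\circ)=(E-E_\circ)\,d\mathbf n$. Grönwall's inequality and (4.10) now give
$$|\varpi-\varpi_\circ|\lesssim h,\qquad|\mathcal R|\lesssim h/r^2,\qquad w\sim1,\tag{4.12}$$
with constants independent of $K$ and $\varepsilon$. In particular, $r$ increases along particles, so $r>r_1$ persists.

For $j\in\{0,1\}$, let $\vartheta_j\doteq\theta-(e^{An}-j\Lambda)h$. By (4.9),
$$\frac{d\vartheta_j}{ds}=\mathcal R-(e^{An}-j\Lambda)\frac{Khw}{r^2}-\int c\,\mathcal K\,d\nu',$$
where $\mathcal K$ is the bracket in (4.9) plus $Ae^{An}h$. Using $1-e^{-t}\le t$, we have
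$$1-\frac{\mu'}{\mu_0}e^{-\theta'}\le\theta'+\varepsilon\le2e^{An}h.$$
Together with $\psi\le\psi_{\rm s}$ and the choice of $A$, this shows that $\mathcal K\ge0$.

If a particle has $\vartheta_0=0$, it maximizes $\theta$ among the particles at its position. Then $c\ge0$ by (4.8), and (4.12) gives $d\vartheta_0/ds<0$ for large $K$. If instead $\vartheta_1=0$, then $c\le0$. Since $\Lambda-e^{An}\ge1$, we get $d\vartheta_1/ds>0$. In either case the particle violated the non-strict inequality slightly earlier, which is a contradiction. This proves (4.11).

**Step 3: global existence and decay.** We now have $y\sim1$ and $0<a\le1$, so $P=\mu^2a/y\lesssim1$. Thus $dr/du=w/P\gtrsim1$ along particles. The least radius $r_{\rm in}(u)$ of a particle on $C_u$ therefore satisfies $r_{\rm in}\gtrsim1+u$, and the solution is flat for $r\le r_{\rm in}$.

For $r\ge r_{\rm in}$, (4.12) gives $D\sim1$ and $|D-1|\lesssim r^{-1}$. Integrate $d\log a=-\frac{\mu^2}{ry}d\mathbf n$ and (2.8), using $b=D/a$ and $\mu^2/P=y/a$. This yields
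$$a,b\sim1,\qquad|a-1|+|b-1|\lesssim r_{\rm in}^{-1},\qquad|V_x|+\frac{|a-b|}r\lesssim r_{\rm in}^{-2}.\tag{4.13}$$

Ingoing null rays satisfy $dr/du=-b/2\sim-1$. Hence $u$ and $x\sim r$ are bounded in the past of any such ray, and that region has finite volume. By Fact 2 and flatness for $r\le r_1$, there is no first singularity. A ray which starts on $C_{u_1}$ at radius $r$ reaches the center after a time comparable to $r$. So the development covers $\{u\ge u_1,\ x\ge0\}$.

The function $f$ is bounded, and $\ell$ and $\theta$ range over bounded intervals. Thus $\int d\nu\lesssim\sup f$. The frame components of the momenta are bounded, so the moments are $O(r^{-2})$. Since they and $Q/r^2$ vanish for $r<r_{\rm in}$, Part 3 follows.

**Step 4: completeness.** Consider a causal geodesic with angular momentum $k$ and projected velocity $P\underline L+\tilde PL$, so that $2P\tilde P\ge k^2/r^2$. Then
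$$\frac{dP}{ds}=\frac12V_xP^2-\frac{k^2a}{r^3},\qquad\frac{d\tilde P}{ds}=-\frac12V_xP\tilde P+\frac{k^2b}{2r^3}.$$
By (4.13),
$$\Big|\frac d{ds}\log(P+2\tilde P)\Big|\lesssim(1+u)^{-2}\frac{du}{ds}.$$
In the flat region $P+2\tilde P$ is twice the Minkowski energy, so it is unchanged on passing through the center. It is therefore bounded. Hence $u$ and $r$ grow at most linearly in $s$, and the geodesic is complete.

For ingoing radial null geodesics, this estimate shows that the affine length is comparable to the elapsed $u$. Thus $\mathcal I^+$ is future complete. ∎

### 4.5 The global structure of the development

*Proof of Part 1 of Theorem 2.* By (2.6), (3.8), and Proposition 4.2, the particles on $C_{u_1}$ satisfy
$$|r-r_{\rm s}|+|y-y_\circ(n,r)|\lesssim\tau+C_\tau\delta^{1/4}.$$
In particular $a>0$ there, so $C_{u_1}$ can be prolonged to infinity in electrovacuum. If it starts on $\Sigma$, we also complete it to the past by a flat cone. Choosing $\tau$ and then $\delta$ small, we can apply Proposition 4.3.

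It remains to attach the exterior for $u\le u_1$. For $u\le u_0$, we take the static development of $\Sigma\cap\{r\ge R+\delta\}$. The curve $\mathcal Z$ is timelike, since its tangent is
$$\underline L+\Big(\frac{\mu_0^2}{2\Pi^2}+O(\sigma)\Big)L.\tag{4.14}$$
Near $\mathcal Z$ the solution is Reissner–Nordström with parameters $(\tilde M,\tilde e)$. On $\mathcal Z\cap\{u\le0\}$ we have $a,b\sim1$, by (4.5) and $D\sim1$. On the rest of $\mathcal Z$, (4.4) gives
$$\frac{\mu_0^2}\Pi\,a=\bar E-\frac{\mu_0^2N}\rho+\bar w+O(\sigma),\qquad\Pi\,b=\bar E-\frac{\mu_0^2N}\rho-\bar w+O(\sigma).\tag{4.15}$$

*Dispersion.* Suppose that we are in the outgoing case, or that $\tilde e>\tilde M$. Then $D>0$ along $\mathcal Z$, so $a$ remains positive and we can prolong every cone to $r=\infty$.

Outside the compact set $\mathcal T$, the region $u\le u_1$ is static, with $r$ and $D$ bounded below. A future-inextendible causal geodesic either eventually stays in this static region or enters $\{u>u_1\}$. In the first case, its conserved energy shows that it is complete. In the second case, Proposition 4.3 applies. This proves the claims for $\tilde e>\tilde M$, and all claims about the past.

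*Collapse.* Suppose that we are in the ingoing case and $\tilde e\le\tilde M$. By (4.2), $N\ge N_*-O(\delta)$. Let $r_\pm$ be the horizon radii of $(\tilde M,\tilde e)$. By Part 2 of Lemma 3.1, for small $\sigma$ and $\delta$, the curve $\mathcal Z$ starts in $r>r_+$ and has $r<r_-$ at $u=u_{\rm b}$. By Part 3 of that lemma and (4.15), along $\mathcal Z$,
$$b\gtrsim1\ \text{ for }u\le u_{\rm b},\qquad a\gtrsim1\ \text{ for }u\ge u_{\rm b}.\tag{4.16}$$

For $u\le u_{\rm b}$, the curve $\mathcal Z$ therefore lies in the ingoing Eddington–Finkelstein chart $-D\,dv^2+2\,dv\,dr$. Prolong these cones in that chart to $v=\infty$. For large $v$, the attached region contains all of $\{r\ge r_-\}\cap J^+(\Sigma)$. On the last cone $C_{u_{\rm b}}$, the radius increases to $r_-$.

For $u\ge u_{\rm b}$, prolong the cones to $r=\infty$ and attach the solution of Proposition 4.3. Of this region, keep only the part strictly before the ingoing ray through the sphere $C_{u_{\rm b}}\cap\{r=r_-\}$. That ray is a Cauchy horizon.

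The resulting spacetime contains the complete Reissner–Nordström null infinity and the horizon $r=r_+$. Since $b>0$ propagates from $\Sigma$, we have $r\le r_+$ behind this horizon, so it is the event horizon. If $\tilde e<\tilde M$, the spheres with $r_-<r<r_+$ in the attached chart are trapped.

*Maximality.* In every case, each point lies on an ingoing ray from $\Sigma$ and on an outgoing ray from $\Gamma\cup\Sigma$. Each ingoing ray reaches the center, either within $\mathcal T$ or by Proposition 4.3, and bounds a compact region. So we have constructed a future development of $\Sigma$.

A future-inextendible timelike curve must leave each of these compact regions. Its past then meets $\Sigma$ in an unbounded set, so it has no endpoint in any larger development. The development is therefore maximal. It is flat near the center by Propositions 4.2 and 4.3.

*Absence of trapped surfaces.* Let $\tilde e=\tilde M$. Then $D\ge0$ in the exterior, so (4.16) gives $a\ge0$ on $\mathcal Z$. Since $a$ is nonincreasing along cones and constant outside the matter, $a\ge0$ for $u\le u_1$. For $u\ge u_1$ we have (4.13). To the past of $\Sigma$, the outgoing expansion is positive by Raychaudhuri's equation.

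We conclude with a barrier argument, as in [KU22]. Let $S$ be any closed spacelike surface. At a minimum of retarded time on $S$, the surface touches an outgoing cone from the inside. Its expansion along $L$ at that point is at least $2a/r\ge0$, so $S$ is not trapped. ∎

### 4.6 The threshold

*Proof of Part 2 of Theorem 2.* By the implicit function theorem applied to the integral form of (2.5), $\tilde M$ depends smoothly on $\varphi$, already in the $L^1$ norm. Since $\tilde e=\mathfrak eN$, (4.2) shows that $\tilde M/\tilde e$ has positive derivative along every ray. It is less than $1$ for small $N$ and greater than $1$ at $N=N_1$. Both claims follow. ∎

*Proof of the existence part of Theorem 1.* It remains to make the critical mass exactly $M$. Fix $N=N_*$ and let $\hat\varphi$ concentrate at a point $(R,w,\ell_0)\in B$. By the proof of Lemma 4.1,
$$\tilde M/N_*\to\sqrt{w^2+\mu_0(R)^2}+\tfrac12N_*\psi(R).$$
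This limit is greater than $\mathfrak e$ if $|w|>w_0$ and less than $\mathfrak e$ if $|w|<w_0$. So some convex combination $\hat\varphi$ of two such profiles has $\tilde M=\tilde e=M$ at $N=N_*$. Let $\Psi_\lambda$ be the data with seed $\lambda N_1\hat\varphi$, and let $\lambda_*=N_*/N_1$. The family is smooth by (2.5), and Theorem 2 gives the remaining assertions. ∎

**Corollary 4.4.** *Let $\varphi\in\mathfrak S$ with $\tilde e>\tilde M$. Let $T_{\rm disp}$ be the Bondi time between $C_{u_0}$ and the first cone on which the whole beam has reached $r\ge r_1$. As $\tilde e/\tilde M\searrow1$, uniformly in $\varphi$,*
$$T_{\rm disp}=\frac{2\pi\tilde M^2}{\sqrt{\tilde e^2-\tilde M^2}}+O(1).$$

*Proof.* The final cone has $u\in[u_{\rm b},u_1]$. In the exterior, Bondi time satisfies $dU=du/a=dv-2\,dr/D$, where $Lv=2/b$ and $\underline Lv=0$. The bounds (4.16) hold for every $N\le N_1$. Together with (4.14), they show that along $\mathcal Z$ the change in $v$ before $u_{\rm b}$ and the change in $U$ after $u_{\rm b}$ are bounded. Hence
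$$T_{\rm disp}=2\int_{r_{\rm b}+O(\sigma)}^{R+O(\sigma)}\frac{r^2\,dr}{(r-\tilde M)^2+\tilde e^2-\tilde M^2}+O(1).$$
The endpoints lie on opposite sides of $\tilde M$ and stay away from it. Expanding $r^2$ about $\tilde M$ gives the result. ∎

## 5 Sharpness of the parameter range

The following proposition proves the converse in Theorem 1. The propagation of $\varpi-Q$ follows [KM26], and the estimate at the endpoint is modeled on [Lee26]. The additional observation is that the relevant mass is $\mu$, which includes the angular momentum.

**Proposition 5.1.** *Consider spherically symmetric data on $\Sigma=\mathbb R^3$ with $D>0$. If the future development contains a sphere $S$ with $r=\varpi=|Q|=M$, then some particle satisfies $\mathfrak m^2+\ell^2/M^2<\mathfrak e^2$.*

*Proof.* Suppose not. Since $\mathfrak e>0$, we have $Q\ge0$. We also have $a,b>0$ on $\Sigma$, and hence $b>0$ to its future. Since $D=0$ at $S$, it follows that $a=0$ there.

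Follow the outgoing cone through $S$ back to a point $q\in\Gamma\cup\Sigma$, where $a>0$. Let $x_0$ be the first zero of $a$ on this cone. By (2.7), $r$, $\varpi$, and $Q$ are constant between $x_0$ and $S$, so we may take $S$ to lie at $x_0$.

Consider the path which runs from the center along $\Sigma$ to $q$ (if $q\notin\Gamma$) and then along the cone to $S$. On this path $r\le M$, so $\mu\ge\mathfrak e$. Before $S$ we have $a,b>0$, so $E\ge\mu\sqrt D$. Moreover,
$$D=\Big(1-\frac Qr\Big)^2-\frac{2(\varpi-Q)}r,\qquad d(\varpi-Q)=\Big[E-\mathfrak e\Big(1-\frac Qr\Big)\Big]d\mathbf n.$$
Thus $\varpi-Q$ is nondecreasing wherever it is nonpositive. It vanishes at the center, so $\varpi\ge Q$ along the whole path. In other words,
$$ab\le(1-Q/r)^2.\tag{5.1}$$

Now let $x\nearrow x_0$. Since $a$ is nonincreasing, $0\le M-r\le a(x)(x_0-x)$. By the Cauchy–Schwarz inequality, $\mathfrak e\le\mu$, and (2.7),
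$$(M-Q)^2=\Big(\mathfrak e\int_x^{x_0}\!\!\int P\,d\nu\,dx\Big)^2\le\Big(\int_x^{x_0}\!\!\int P^2\,d\nu\,dx\Big)\Big(\int_x^{x_0}\!\!\int\mu^2\,d\nu\,dx\Big)\le Ma(x)\cdot o(1).$$
Hence $(1-Q/r)^2=o(a)$. Dividing (5.1) by $a$ gives $b(x_0)\le0$, a contradiction. ∎
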